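\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\rD}{\mathrm{d}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

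\title{Universality of incompressible Euler fluids on cohomogeneity one manifolds of dimension four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We exhibit a closed four-manifold and a closed five-manifold, each with an explicit real-analytic metric, on which the incompressible Euler equations are universal for Hamiltonian dynamics. Every symplectic embedding of a ball, in every dimension, is a smooth limit of rescaled return maps of the Euler flow on finite-dimensional invariant manifolds of smooth global solutions. Consequently, every hyperbolic set of every diffeomorphism occurs in the phase space of one fixed fluid. The five-manifold has cohomogeneity one under a compact group, the four-manifold is locally of cohomogeneity one, and all of the solutions share this symmetry.
\end{abstract}

\section{Introduction}

Let $(M,\sg)$ be a closed Riemannian manifold. An ideal incompressible fluid on $M$ has a velocity field $u$ and a pressure $p$ that satisfy
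\begin{equation}\label{Euler}
    \partial_t u+\nabla_u u+\nabla p=0,\qquad \nabla\cdot u=0.
\end{equation}
A smooth solution is determined by its initial velocity, so \eqref{Euler} defines a local flow on the Fr\'echet space $\fX_{\mathrm{div}}(M)$ of smooth divergence-free vector fields. We call it the \emph{Euler flow}. Arnold \cite{Arnold} related it to the geodesic flow on the group of volume-preserving diffeomorphisms, and a central aim since then has been to find out how complicated it can be.

Tao \cite{Tao17,Tao19} set out two expectations. The first is that a smooth solution breaks down in finite time on some closed manifold. The second, which he proposed as a route to the first, is that the Euler flow is \emph{universal}, meaning that it can imitate essentially arbitrary dynamics. Buttsworth and Orchard \cite{BO} proved that breakdown is impossible for solutions invariant under a compact group of isometries acting with cohomogeneity one. Without such symmetry, smooth blow-up has since been obtained by other methods, on $\R^3$ by OpenAI \cite{OpenAI} and on the three-torus by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. Shao, Wei and Zhang \cite{SWZ} have obtained it for axisymmetric flows in $\R^3$, which have cohomogeneity two.

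The published universality theorems for the Euler flow build a new manifold for each system to be imitated. Tao \cite{Tao17} embedded each energy-conserving quadratic ODE on $\R^n$ in the Euler flow of a manifold whose dimension grows quadratically in $n$, and he singled out this growth as a limitation. Torres de Lizaur \cite{TdL} showed that every flow on a closed manifold can be embedded after a small perturbation, with $(M,\sg)$ again depending on the flow. Cardona, Miranda and Peralta-Salas \cite{CMP} used his work to obtain a Turing complete Euler flow on a manifold of very large dimension. In low dimensions there are families of periodic and quasi-periodic solutions \cite{EPT,HP}. There are also universality theorems for \emph{steady} three-dimensional fluids \cite{BFP,CMPP}, but these concern the paths of particles inside a single fixed point of the Euler flow. This leaves the following question.

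\begin{question}\label{Q}
    Is there one closed Riemannian manifold, of small dimension, whose Euler flow is universal for dynamical systems of all dimensions?
\end{question}

We answer Question \ref{Q} affirmatively for Hamiltonian dynamics, which is the class to which the Euler equations themselves belong. We do so inside the cohomogeneity one setting of \cite{BO}. The manifolds are
$$M_4=S^1\times(\Gamma\backslash\mathrm{Nil})\qquad\text{and}\qquad M_5=S^1\times\SO(3)\times S^1,$$
where $\Gamma$ is a lattice in the three-dimensional Heisenberg group $\mathrm{Nil}$. They carry the real-analytic metrics defined by \eqref{frames} below, which can be taken arbitrarily close to the usual product metrics. The compact group $G=\SO(3)\times S^1$ acts on $M_5$ isometrically and with cohomogeneity one, and $G=\mathrm{Nil}$ acts in the same way on a cover of $M_4$. We write $\fX^G_{\mathrm{div}}(M)$ for the space of $G$-invariant fields in $\fX_{\mathrm{div}}(M)$.

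\begin{thm}\label{main}
    Let $(M,\sg)$ be $M_4$ or $M_5$. Let $m\ge1$, and let $F:U\to\R^{2m}$ be a smooth symplectic embedding of an open ball $U\subseteq\R^{2m}$. For any compact $K\subset U$, $k\in\N$ and $\e>0$, there is a $(2m+2)$-dimensional submanifold $\cN\subset\fX^G_{\mathrm{div}}(M)$ with the following properties.
    \begin{enumerate}[(i)]
        \item Solutions of \eqref{Euler} that start in $\cN$ are smooth and remain in $\cN$ for all $t\in\R$. The Euler flow on $\cN$ is Hamiltonian, with compact energy levels.
        \item One energy level contains a $2m$-dimensional transversal $\Sigma$, with first return map $\Pi$. There is an embedding $\psi:U'\to\Sigma$ of an open ball $U'\supset K\cup F(K)$ such that $\psi^{-1}\circ\Pi\circ\psi$ is defined and symplectic near $K$, and
        $$\|\psi^{-1}\circ\Pi\circ\psi-F\|_{C^k(K)}<\e.$$
    \end{enumerate}
\end{thm}

The metric is fixed once and for all, and $m$, $F$, $K$, $k$ and $\e$ enter only through the initial data. Thus any behaviour of symplectic maps that survives small perturbations occurs in each of these two fluids. The next result is one instance, and it is not restricted to conservative systems.

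\begin{cor}\label{hyperbolic}
    Let $(M,\sg)$ be $M_4$ or $M_5$. Every neighbourhood of zero in $\fX^G_{\mathrm{div}}(M)$ contains a compact invariant set $\mathcal{K}$ with the following property. If $\Lambda$ is a hyperbolic set of a smooth diffeomorphism $f$ of a closed manifold of any dimension, then the Euler flow on some compact invariant subset of $\mathcal{K}$ is topologically conjugate to a suspension of $f|_\Lambda$ with a continuous roof function.
\end{cor}

Taking products with flat tori gives the same conclusions in every dimension at least four. Four is the lowest dimension possible for this kind of symmetry, because cohomogeneity one fluids in dimensions two and three have at most one degree of freedom (see the remark at the end of Section \ref{geometry}). We do not settle Question \ref{Q} for non-symmetric three-dimensional fluids or for flat metrics. Also, Theorem \ref{main} does not contain the theorem of \cite{TdL}, which produces smooth invariant manifolds carrying non-conservative flows.

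The proof rests on the observation in \cite{BO} that an invariant fluid crosses the orbits with a single time-dependent flux. We place $m$ linear oscillators in disjoint layers of the fluid, where they interact only through this flux. A transported momentum fixes their frequencies. The same momentum exerts a force on the flux, through the warped product mechanism of \cite{Tao19}, and we use this force as a control that is stored in the initial data. Addressing many oscillators with one control by giving them different frequencies is an idea from ensemble control \cite{LK}, and enlarging a set of available motions by taking limits is standard in geometric control \cite{Jurdjevic}. The formulation of universality through rescaled return maps is due to Turaev \cite{Turaev}, whose approximation theorem we use; see also \cite{BT,GM}.

The remaining sections are arranged as follows. Section \ref{geometry} defines the two metrics and derives the equations for invariant fluids. Section \ref{solutions} constructs the invariant manifolds $\cN$ and shows that their return maps approximate compositions of a few elementary maps. Section \ref{universality} shows that these compositions approximate all symplectic maps after rescaling, which proves Theorem \ref{main}. Section \ref{hypsection} deduces Corollary \ref{hyperbolic}.

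\section{Invariant geometry}\label{geometry}

In this section, we define the two Riemannian manifolds and reduce \eqref{Euler} to a system in one space variable. The reduced system has the same form in both cases.

\subsection{The two metrics}

Let $r$ be the coordinate on the first factor $S^1=\R/2\pi\Z$. A prime denotes a derivative of a function of one variable or an $r$ derivative, and $\av{\cdot}$ denotes the mean over $S^1$. Fix any $\kappa\in(0,1)$, and set
\begin{equation}\label{bdef}
    b(r)=\frac{1-\kappa^2}{1-2\kappa\cos r+\kappa^2}=\sum_{n\in\Z}\kappa^{|n|}e^{inr}.
\end{equation}
Then $b>0$ and $\av{b}=1$, and no Fourier coefficient of $b$ vanishes.

On $G=\mathrm{Nil}$, choose left-invariant vector fields $E_1,E_2,Z$ with $[E_1,E_2]=Z$ and $Z$ central. These descend to $\Gamma\backslash G$. On $G=\SO(3)\times S^1$, choose left-invariant vector fields $E_1,E_2,E_3,Z$ with $[E_1,E_2]=E_3$, $[E_2,E_3]=E_1$, $[E_3,E_1]=E_2$ and $Z$ central. In both cases, define
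$$Y_1=\cos r\,E_1+\sin r\,E_2,\qquad Y_2=-\sin r\,E_1+\cos r\,E_2,$$
and on $M_5$ put $Y_3=E_3$. The $Y_i$ satisfy the same bracket relations as the $E_i$. Moreover,
$$[\partial_r,Y_1]=Y_2,\qquad[\partial_r,Y_2]=-Y_1,\qquad[\partial_r,Y_3]=[\partial_r,Z]=0.$$
We define $\sg$ by declaring the following frames to be orthonormal:
\begin{equation}\label{frames}
\begin{aligned}
    M_4:&\qquad b^{-1/2}\partial_r,\quad Y_1,\quad(1+\kappa)^{1/2}Y_2,\quad b^{1/2}Z;\\
    M_5:&\qquad b^{-1/2}\partial_r,\quad Y_1+\kappa Z,\quad Y_2,\quad Y_3,\quad b^{1/2}Z.
\end{aligned}
\end{equation}
Left translations by $G$ act isometrically on $S^1\times G$, and their orbits are the level sets of $r$. As $\kappa\to0$, the metrics converge to product metrics.

A vector field on $M$ is called \emph{$G$-invariant} if its lift to $S^1\times G$ is invariant. Equivalently, it has the form
\begin{equation}\label{uform}
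    u=c\,\partial_r+\sum_i v_iY_i+v_0Z,
\end{equation}
where the coefficients depend only on $r$, and the sum is over $i=1,2$ on $M_4$ and $i=1,2,3$ on $M_5$. The powers of $b$ in \eqref{frames} cancel in the volume form, which is therefore the product of $\rD r$ with a Haar measure. Since $G$ is unimodular, $\nabla\cdot u=c'$. Hence $u$ is divergence-free if and only if $c$ is constant.

It is convenient to describe the vertical part of $u$ by the momenta
$$\mu_i=\sg(u,Y_i),\qquad\rho=\sg(u,Z).$$
Expanding $u$ in the frames \eqref{frames} gives
\begin{equation}\label{vmu}
\begin{aligned}
    M_4:&\qquad v_1=\mu_1,\quad v_2=(1+\kappa)\mu_2,\quad v_0=b\rho;\\
    M_5:&\qquad v_1=\mu_1+\kappa\rho,\quad v_2=\mu_2,\quad v_3=\mu_3,\quad v_0=\kappa\mu_1+\kappa^2\rho+b\rho.
\end{aligned}
\end{equation}
Thus an element of $\fX^G_{\mathrm{div}}(M)$ is the same as a number $c$ together with smooth functions $\rho$ and $\mu=(\mu_i)$ on $S^1$.

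\subsection{The equations for invariant fluids}

Define linear maps $A,B$ and a function $h$, on $\R^2$ and $\R^3$ respectively, by
\begin{equation}\label{ABh}
\begin{aligned}
    M_4:&\quad A\mu=(-(1+\kappa)\mu_2,\mu_1),&B\mu&=(\mu_2,-\mu_1),&h(\mu)&=\tfrac12\big(\mu_1^2+(1+\kappa)\mu_2^2\big);\\
    M_5:&\quad A\mu=\kappa(0,\mu_3,-\mu_2),&B\mu&=(\mu_2,-\mu_1,0),&h(\mu)&=\kappa\mu_1.
\end{aligned}
\end{equation}
In both cases, the flow of $A$ is periodic and preserves $h$. Put $\sigma=1$ on $M_4$ and $\sigma=\rho$ on $M_5$.

\begin{prop}\label{reduced}
    Suppose that the smooth functions $c(t)$, $\rho(t,r)$ and $\mu(t,r)$ satisfy
    \begin{equation}\label{PDE}
    \begin{aligned}
        (\partial_t+c\,\partial_r)\rho&=0,\\
        (\partial_t+c\,\partial_r)\mu&=(cB+\rho A)\mu,\\
        \dot c&=-\tfrac12\av{b'\rho^2}-\av{\sigma\,\rD h_\mu(B\mu)}.
    \end{aligned}
    \end{equation}
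    Then the field $u$ given by \eqref{uform} and \eqref{vmu} solves \eqref{Euler} with a smooth pressure $p(t,r)$.
\end{prop}
\begin{proof}
    For any vector field $Y$, we have $\sg(\nabla_uu,Y)=u\,\sg(u,Y)-\sg(u,[u,Y])-\frac12Y|u|^2$. So, with $\tilde p=p-\frac12|u|^2$, the first equation of \eqref{Euler} says that
    \begin{equation}\label{tested}
        (\partial_t+u)\,\sg(u,Y)-\sg(u,[u,Y])=-Y\tilde p
    \end{equation}
    for each $Y$ in a time-independent frame. We look for $\tilde p=\tilde p(t,r)$, and write $D=\partial_t+c\,\partial_r$.

    The field $Z$ commutes with $u$, so \eqref{tested} with $Y=Z$ is $D\rho=0$. On $M_4$, we have $[u,Y_1]=cY_2-v_2Z$ and $[u,Y_2]=-cY_1+v_1Z$, so \eqref{tested} with $Y=Y_1,Y_2$ is
    $$D\mu_1=c\mu_2-v_2\rho,\qquad D\mu_2=-c\mu_1+v_1\rho.$$
    On $M_5$, the same computation gives
    $$D\mu_1=c\mu_2-v_2\mu_3+v_3\mu_2,\qquad D\mu_2=-c\mu_1+v_1\mu_3-v_3\mu_1,\qquad D\mu_3=-v_1\mu_2+v_2\mu_1.$$
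    By \eqref{vmu}, both systems are the second equation of \eqref{PDE}.

    Finally, $\sg(u,\partial_r)=bc$ and $[\partial_r,u]=\sum_iv_i'Y_i+v_0'Z+v_1Y_2-v_2Y_1$, so \eqref{tested} with $Y=\partial_r$ is
    $$b\dot c+b'c^2+\Big(\sum_iv_i'\mu_i+v_0'\rho\Big)+(v_1\mu_2-v_2\mu_1)=-\tilde p'.$$
    This can be solved for a smooth periodic $\tilde p$ exactly when the left side has mean zero. By \eqref{vmu}, the vector $(v_i,v_0-b\rho)$ is obtained from $(\mu_i,\rho)$ by a constant symmetric matrix. The first bracket is therefore an $r$ derivative plus $\rho(b\rho)'$, and its mean is $\frac12\av{b'\rho^2}$. The second bracket equals $-\kappa\mu_1\mu_2$ on $M_4$ and $\kappa\rho\mu_2$ on $M_5$, which is $\sigma\,\rD h_\mu(B\mu)$ in both cases. Since $\av{b}=1$ and $\av{b'}=0$, the condition on the mean is the third equation of \eqref{PDE}.
\end{proof}

\begin{rmk}
    It is essential that the vertical invariant fields do not commute. Consider a closed manifold of cohomogeneity one on which they do commute, and parametrise the orbits so that the volume density is independent of $r$. The horizontal part of an invariant solution is then $c(t)\partial_r$, with $c=0$ if there are nonprincipal orbits \cite{BO}. By \eqref{tested}, the momentum $\sg(u,Y)$ is transported for each local vertical invariant field $Y$ that commutes with $\partial_r$. Hence $u(t)$ is determined by $u(0)$, $x(t)=\int_0^tc$ and $c(t)$, and conservation of energy expresses $c^2$ as a function of $x$. The motion therefore has at most one degree of freedom. This is always the situation in dimensions two and three, because a unimodular Lie algebra of dimension at most two is abelian.
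\end{rmk}

\section{Solutions of the Euler fluid equations}\label{solutions}

We now construct exact finite-dimensional families of solutions of \eqref{PDE}. Each family is a Hamiltonian system containing a potential that we can prescribe almost freely, and we use this freedom to shape its return map.

\subsection{Invariant manifolds}

Let $\cO=\R^2$ and $H=\SL(2,\R)$ in the case of $M_4$, and let $\cO=S^2$ and $H=\SO(3)$ in the case of $M_5$. The group $H$ acts on $\cO$, and its Lie algebra contains $A$ and $B$. We write $X_f$ for the Hamiltonian vector field of a function $f$. Let $\Omega$ be the standard area form on $\cO$, oriented so that $X_h(z)=Az$. On $\cO^m$, define
$$\ell(z)=\sum_{j=1}^mh(z_j),\qquad z=(z_1,\dots,z_m).$$

Fix frequencies $\omega_1,\dots,\omega_m>0$. We call a smooth function $\rho_0:S^1\to\R$ \emph{admissible} if its first Fourier coefficient is nonzero and there are disjoint open intervals $I_1,\dots,I_m$ with $\rho_0=\omega_j$ on $I_j$. Given such a function, choose smooth $\chi_j\ge0$ supported in $I_j$, normalised by $\av{\chi_j^2}=1$ on $M_4$ and by $\omega_j\av{\chi_j}=1$ on $M_5$. To each $(x,c,z)\in S^1\times\R\times\cO^m$ we associate the element of $\fX^G_{\mathrm{div}}(M)$ with horizontal part $c\,\partial_r$ and momenta
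\begin{equation}\label{ansatz}
    \rho(r)=\rho_0(r-x),\qquad\mu(r)=\sum_{j=1}^m\chi_j(r-x)z_j.
\end{equation}
Let $\cN$ be the set of these vector fields, and define the \emph{potential}
\begin{equation}\label{Wdef}
    W(x)=\tfrac12\av{b(\cdot+x)\rho_0^2}.
\end{equation}

\begin{prop}\label{invariant}
    The set $\cN$ is an embedded copy of $S^1\times\R\times\cO^m$ and is invariant under the Euler flow, which acts on it by
    \begin{equation}\label{ODE}
        \dot x=c,\qquad\dot z_j=(cB+\omega_jA)z_j,\qquad\dot c=-W'(x)-\sum_{j=1}^m\rD h_{z_j}(Bz_j).
    \end{equation}
    This system is Hamiltonian, with energy $\cE=\frac12c^2+W(x)+\ell(z)$. Its energy levels are compact, and its solutions exist for all $t\in\R$.
\end{prop}
\begin{proof}
    We can recover $x$ smoothly from the first Fourier coefficient of $\rho$, and then recover $z_j$ by integrating $\mu$ against $\chi_j(\cdot-x)$. So \eqref{ansatz} defines an embedding.

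    Suppose $(x,c,z)$ solves \eqref{ODE}. The first equation of \eqref{PDE} holds because $\dot x=c$. The second holds because $\rho=\omega_j$ on the support of $\chi_j(\cdot-x)$. For the third, \eqref{Wdef} gives $\frac12\av{b'\rho^2}=W'(x)$, while the normalisation and the disjoint supports of the $\chi_j$ give
    $$\av{\sigma\,\rD h_\mu(B\mu)}=\sum_j\rD h_{z_j}(Bz_j).$$
    By Proposition \ref{reduced}, we obtain a solution of \eqref{Euler}.

    Equip $\cO^m$ with the symplectic form $\sum_j\omega_j^{-1}\Omega_j$, where $\Omega_j$ is $\Omega$ on the $j$th factor. Then $X_\ell=(\omega_jAz_j)_j$. Since $B$ preserves $\Omega$ and $\cO$ is simply connected, there is a function $J$ with $X_J=(Bz_j)_j$. Put $P=c-J(z)$, and take $(x,P)$ as a further pair of canonical coordinates. Hamilton's equations for $\cE=\frac12(P+J)^2+W+\ell$ are
    $$\dot x=c,\qquad\dot P=-W'(x),\qquad\dot z=cX_J+X_\ell.$$
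    They give $\dot c=-W'+\rD J(X_\ell)=-W'-\rD\ell(X_J)$, so they are equivalent to \eqref{ODE}. Finally, $\ell$ is proper and bounded below on $\cO^m$. Hence $\cE$ is proper, and the flow is complete.
\end{proof}

Up to an additive constant, $\cE$ is the mean kinetic energy of the fluid. The next lemma shows that the potential is at our disposal, whatever the frequencies are.

\begin{lem}\label{potential}
    Fix $\omega_1,\dots,\omega_m>0$. The functions $E-W$, where $E\in\R$ and $W$ is the potential of an admissible $\rho_0$, are dense in $C^0(S^1)$.
\end{lem}
\begin{proof}
    Let $w$ be a real trigonometric polynomial. By \eqref{bdef}, we have $\av{b(\cdot+x)e^{in\,\cdot}}=\kappa^{|n|}e^{-inx}$, so there is a real trigonometric polynomial $f$ with $\frac12\av{b(\cdot+x)f}=-w(x)$. For large $E$, the function $\rho_*=\sqrt{f+2E}$ is smooth, and substituting it in \eqref{Wdef} gives $W=E-w$. The map $\rho_0\mapsto W$ is continuous from $L^2(S^1)$ to $C^0(S^1)$. Admissible functions are dense in $L^2(S^1)$, because the intervals $I_j$ may be arbitrarily short. It remains to approximate $\rho_*$ by admissible functions.
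\end{proof}

\subsection{Return maps}

Fix an energy $E$, and put $w=E-W$. On the part of $\{\cE=E\}$ where $c>0$, we have $c=\sqrt{2(w(x)-\ell(z))}$, and we may use $x$ as the independent variable. Then \eqref{ODE} becomes
\begin{equation}\label{xtime}
    \frac{\rD z_j}{\rD x}=Bz_j+\frac{\omega_j}{\sqrt{2(w(x)-\ell(z))}}\,Az_j,\qquad\ell(z)<w(x).
\end{equation}
The set $\Sigma=\{\cE=E,\ x=0,\ c>0\}$ is transverse to the flow within the energy level, and we identify it with $\{z\in\cO^m:\ell(z)<w(0)\}$. Let $\Pi$ be the map from $x=0$ to $x=2\pi$ defined by \eqref{xtime}. Where it is defined, $\Pi$ is the first return map to $\Sigma$. It is symplectic, since \eqref{xtime} is generated by the Hamiltonian $J-\sqrt{2(w(x)-\ell)}$.

From now on, fix rationally independent numbers $\alpha_1,\dots,\alpha_m>0$, and use the symplectic form $\Omega_\alpha=\sum_j\alpha_j^{-1}\Omega_j$ on $\cO^m$. We will take $\omega_j=\nu\alpha_j$ with $\nu$ large, which only rescales the form used above. The group $H^m$ acts on $\cO^m$ and preserves $\Omega_\alpha$. Let $C=\{e^{tA}:t\in\R\}$, which is a circle in $H$. The torus $C^m\subset H^m$ contains the flow of $\ell$.

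\begin{defin}\label{word}
    For $s\in\R$, $t\ge0$ and $a\in\R$, define
    $$R_s(z)=\big(e^{sB}z_j\big)_j,\qquad T_{t,a}(z)=\bigg(\exp\bigg(\frac{t\alpha_j}{\sqrt{2(a-\ell(z))}}\,A\bigg)z_j\bigg)_j,$$
    where $T_{t,a}$ has domain $\{\ell<a\}$. A \emph{word} is a finite composition of maps $R_s$ with $s\ge0$, maps $T_{t,a}$, and elements of $C^m$. Its \emph{cost} is the sum of the parameters $s$ of its factors $R_s$.
\end{defin}

Since the flow of $\ell$ preserves $\ell$, the map $T_{t,a}$ is the time-$t$ map of the Hamiltonian $-\sqrt{2(a-\ell)}$.

Many of our maps are defined only on open subsets, and compositions are always taken on their natural domains. We write $\Phi_n\to\Phi$ if each compact subset of the domain of $\Phi$ lies in the domain of $\Phi_n$ for all large $n$, and $\Phi_n$ converges to $\Phi$ on it in $C^k$ for every $k$. Composition respects this convergence. If vector fields converge in this sense, then so do their time-one maps. By a diagonal argument, a limit of limits of maps in a given class is again a limit of maps in that class.

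\begin{prop}\label{realise}
    Let $\Phi$ be a word of cost $2\pi$. There is a sequence of choices of frequencies $\omega_j=\nu\alpha_j$, admissible functions $\rho_0$ and energies $E$ for which the return maps satisfy $\Pi_n\to\Phi$, and the functions $w_n=E-W$ satisfy $w_n(0)\to\infty$.
\end{prop}
\begin{proof}
    As $a\to\infty$, the map $T_{t\sqrt{2a},\,a}$ converges to $(e^{t\alpha_jA})_j$. By Kronecker's theorem, these elements, for $t\ge0$, are dense in $C^m$. We may therefore assume that $\Phi$ has only factors of the forms $R_s$ and $T_{t,a}$. Let $t_*$ be the sum of the parameters $t$ of the latter.

    We first allow $w$ in \eqref{xtime} to be a step function. For large $\nu$, divide $[0,2\pi]$ into consecutive intervals, one for each factor of $\Phi$, in the order in which the factors are applied.
    \begin{itemize}
        \item To $T_{t,a}$, assign an interval of length $t/\nu$ on which $w=a$. In the variable $\nu x$, the right side of \eqref{xtime} on this interval is the vector field generating $T_{t,a}$, plus $\nu^{-1}(Bz_j)_j$. So the map across the interval converges to $T_{t,a}$ as $\nu\to\infty$.
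        \item To $R_s$, assign an interval of length $s(1-t_*/(2\pi\nu))$ on which $w=\nu^4$. Here the second term of \eqref{xtime} is $O(\nu^{-1})$ on compact sets, together with all of its derivatives. So the map across the interval converges to $R_s$.
    \end{itemize}
    The lengths add up to $2\pi$ because $\Phi$ has cost $2\pi$. Hence the map $\Pi^\nu$ across $[0,2\pi]$ converges to $\Phi$.

    Now fix $\nu$, and let $w$ be the corresponding step function. By Lemma \ref{potential}, there are admissible functions $\rho_0$ and energies $E$ for which the functions $w_n=E-W$ satisfy
    $$w_n\ge w,\qquad w_n\to w\ \text{ almost everywhere},\qquad w_n(0)\to\infty.$$
    Consider the solutions of \eqref{xtime}, for the step function $w$, that start in a compact subset of the domain of $\Pi^\nu$. In a small tube around them, $w(x)-\ell(z)$ is bounded below by a positive constant, and hence so is $w_n(x)-\ell(z)$. In this tube, the right side of \eqref{xtime} for $w_n$ and each of its $z$ derivatives are bounded uniformly in $n$. They converge, uniformly in $z$, for almost every $x$. Dominated convergence and Gr\"onwall's inequality, applied to \eqref{xtime} and its variational equations, give $\Pi_n\to\Pi^\nu$. A diagonal argument completes the proof.
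\end{proof}

\section{Universality of the return maps}\label{universality}

By Proposition \ref{realise}, it suffices to approximate $F$ by rescaled words of cost $2\pi$. There are two obstacles. Every nonlinear factor of a word is generated by a convex function of the single quantity $\ell$, and the total cost is limited. We first show that a small class of convex shears generates all symplectic maps. We then show that any composition of these shears can be reproduced, at a small enough scale, with arbitrarily small cost.

\subsection{Compositions of shears}

Give $\R^{2m}$ the coordinates $\zeta=(\xi,\eta)\in\R^m\times\R^m$ and the standard symplectic form, so that $X_f=(\partial_\eta f,-\partial_\xi f)$. For a linear form $\lambda$ on $\R^{2m}$ and a function $f$ of one variable, the time-one map of the Hamiltonian $f\circ\lambda$ is the \emph{shear}
$$S[f,\lambda](\zeta)=\zeta+f'(\lambda(\zeta))X_\lambda.$$
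It preserves $\lambda$, so $S[f,\lambda]\circ S[\tilde f,\lambda]=S[f+\tilde f,\lambda]$. If $L$ is linear and symplectic, then $L\circ S[f,\lambda]\circ L^{-1}=S[f,\lambda\circ L^{-1}]$.

\begin{defin}\label{basic}
    A \emph{basic profile} is a function $f(s)=ts$ with $t\in\R$, or a function $f(s)=-t\sqrt{a-s}$ on $(-\infty,a)$ with $t,a>0$. A linear form $\lambda$ is \emph{positive} if $\lambda(\partial_{\xi_1})>0$. A \emph{basic shear} is a map $S[f,\lambda]$ with $f$ a basic profile and $\lambda$ positive. A map is \emph{attainable} if it is a limit of finite compositions of basic shears.
\end{defin}

Compositions and limits of attainable maps are attainable. We will use the following approximation theorem.

\begin{thm}[Turaev \cite{Turaev}]\label{turaev}
    Let $F:U\to\R^{2m}$ be a smooth symplectic embedding of an open ball $U\subseteq\R^{2m}$. For any compact $K\subset U$, $k\in\N$ and $\e>0$, there is a finite composition of H\'enon-like maps
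    \begin{equation}\label{henon}
        (\xi,\eta)\mapsto(\eta,-\xi+\nabla V(\eta)),\qquad V:\R^m\to\R\ \text{ a polynomial},
    \end{equation}
    that lies within $\e$ of $F$ in $C^k(K)$.
\end{thm}

\begin{prop}\label{attainable}
    Every smooth symplectic embedding of an open ball $U\subseteq\R^{2m}$ into $\R^{2m}$ is attainable.
\end{prop}
\begin{proof}
    The vectors $X_\lambda$ with $\lambda$ positive span $\R^{2m}$, so the linear profiles give all translations. For the other profiles, we use the expansion
    \begin{equation}\label{taylor}
        -\sqrt{a-s}=-\sqrt a+\frac{s}{2a^{1/2}}+\frac{s^2}{8a^{3/2}}+\frac{s^3}{16a^{5/2}}+O(a^{-7/2})\qquad\text{as }a\to\infty,
    \end{equation}
    which holds in $C^k$ on bounded sets for every $k$.

    We first obtain the linear maps. Multiply \eqref{taylor} by $4a^{3/2}$, cancel the linear term with a translation, and let $a\to\infty$. This shows that the transvection $\tau_\lambda=S[s^2/2,\lambda]$ is attainable for positive $\lambda$. Since $\tau_{-\lambda}=\tau_\lambda$, and since we may take limits, $\tau_\lambda$ is attainable for every $\lambda$. Given $\lambda\ne0$, choose linear symplectic coordinates $(\tilde\xi,\tilde\eta)$ with $\lambda=\tilde\xi_1$. The product $\tau_{\tilde\xi_1}\tau_{\tilde\eta_1}$ fixes all coordinates except $(\tilde\xi_1,\tilde\eta_1)$, on which it acts by
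    $$\begin{pmatrix}1&0\\-1&1\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix}=\begin{pmatrix}1&1\\-1&0\end{pmatrix}.$$
    This matrix has order six, so $\tau_\lambda^{-1}=\tau_{\tilde\eta_1}(\tau_{\tilde\xi_1}\tau_{\tilde\eta_1})^5$ is attainable. The maps $\tau_\lambda^{\pm1}$ generate the linear symplectic group. Hence all affine symplectic maps are attainable, and conjugation by them preserves attainability.

    Next, let $\mathcal{P}$ be the vector space of polynomials $f$ such that $S[tf,\lambda]$ is attainable for all $t\in\R$ and all $\lambda$. It contains the polynomials of degree at most two. Conjugation by translations shows that $\mathcal{P}$ is invariant under $f\mapsto f(\cdot+s_0)$. By taking finite differences, if $\mathcal{P}$ contains a polynomial of degree $n$, then it contains all polynomials of degree at most $n$.

    Multiply \eqref{taylor} by $16ta^{5/2}$ with $t>0$, cancel the terms of degree at most two, and let $a\to\infty$. This shows that $S[ts^3,\lambda]$ is attainable for $t>0$ and positive $\lambda$. The linear symplectic group acts transitively on nonzero linear forms, so the same holds for all $\lambda$. Replacing $\lambda$ by $-\lambda$ reverses the sign of $t$. Thus $s^3\in\mathcal{P}$.

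    Suppose $s^n\in\mathcal{P}$ for some $n\ge3$. For $\theta>0$, put $\Theta=S[\theta s^n/n,\xi_1]$, which sends $\eta_1$ to $\eta_1-\theta\xi_1^{n-1}$. For any $t\in\R$, the map
    $$\Theta^{-1}\circ S[t\theta^{-2}s^2,\eta_1]\circ\Theta$$
    is attainable, and it is the time-one map of $t(\xi_1^{n-1}-\theta^{-1}\eta_1)^2$. As $\theta\to\infty$, it converges to $S[ts^{2n-2},\xi_1]$. By linear conjugation, $s^{2n-2}\in\mathcal{P}$. Since $2n-2>n$, the space $\mathcal{P}$ contains every polynomial.

    Finally, any polynomial $V(\eta)$ is a linear combination of powers of linear forms in $\eta$. These Poisson commute, so the map $(\xi,\eta)\mapsto(\xi-\nabla V(\eta),\eta)$ is a composition of polynomial shears and is attainable. Composing it with $(\xi,\eta)\mapsto(\eta,-\xi)$ gives \eqref{henon}. Theorem \ref{turaev} now gives the result.
\end{proof}

\subsection{Words of small cost}

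The map $R_s$ moves all of the oscillators in the same way. The next lemma shows that, with the help of $C^m$, we can move them independently.

\begin{lem}\label{cheap}\
    \begin{enumerate}[(i)]
        \item For every $\gamma\ge0$, the identity is a word of cost $\gamma$.
        \item For every $\gamma>0$, there is a neighbourhood of the identity in $H^m$ whose elements, and their inverses, are words of cost at most $\gamma$.
    \end{enumerate}
\end{lem}
\begin{proof}
    The space $H/C$ is the hyperbolic plane or the round sphere. The group $H$ acts on it by isometries, and $C$ is the stabiliser of a point $o$. Moreover, $C$ acts transitively on each distance circle centred at $o$. Put $d(s)=\dist(o,e^{sB}o)$. By \eqref{ABh}, $B$ is not a multiple of $A$, so $d(s)>0$ for all small $s>0$.

    The points $e^{sB}o$ and $e^{-sB}o$ are equidistant from $o$, so $k_1e^{sB}o=e^{-sB}o$ for some $k_1\in C$. Then $e^{sB}k_1e^{sB}$ fixes $o$ and lies in $C$. It follows that $e^{-sB}=k_1e^{sB}k_2$ for some $k_2\in C$. Using the same $k_1$ and $k_2$ in every factor of $H^m$, we see that $R_{-s}$ is a word of cost $s$ for each $s\ge0$. Writing the identity as $R_sR_{-s}$ proves (i).

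    For (ii), let $s>0$ be small. For $k_0\in C$, let $k_0^{(j)}\in C^m$ have $k_0$ in position $j$ and the identity elsewhere. The word $R_sk_0^{(j)}R_{-s}$ has cost $2s$. It acts by $e^{sB}k_0e^{-sB}$ in position $j$, and trivially in the other positions. As $k_0$ varies, the point $e^{sB}k_0e^{-sB}o$ traces out the circle through $o$ with centre $e^{sB}o$. Its distance from $o$ therefore takes every value in $[0,d(s)]$. Consequently, any $g\in H$ with $\dist(o,go)\le d(s)$ lies in $C\,e^{sB}k_0e^{-sB}\,C$ for some $k_0\in C$. Treating the positions one at a time, we find that every element of
    $$\{(g_1,\dots,g_m)\in H^m:\dist(o,g_jo)\le d(s)\text{ for all }j\}$$
    is a word of cost $2ms$. This set is a neighbourhood of the identity and is closed under inversion. It remains to take $s\le\gamma/(2m)$.
\end{proof}

Conjugating $T_{t,a}$ by $g\in H^m$ replaces $\ell$ with $\ell\circ g$. Near a suitable point, this lets us change the differential of $\ell$ in every direction.

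\begin{lem}\label{open}
    There is a point $z^0\in\cO^m$ with $\lambda_0:=\rD\ell_{z^0}\ne0$ such that the map $g\mapsto\rD(\ell\circ g)_{z^0}$ sends every neighbourhood of the identity in $H^m$ onto a neighbourhood of $\lambda_0$ in $T^*_{z^0}\cO^m$.
\end{lem}
\begin{proof}
    The map acts separately on the $m$ factors, so we may assume $m=1$.

    For $M_4$, we have $h(gz)=\frac12z^TQz$ with $Q=g^T\mathrm{diag}(1,1+\kappa)g$. The map $g\mapsto Q$ is an open map from $\SL(2,\R)$ onto the positive definite symmetric matrices of determinant $1+\kappa$. The differential of $h\circ g$ at $z^0=(1,0)$ is the first column of $Q$. This column is nonzero, and its two entries are coordinates on that set of matrices.

    For $M_5$, we have $h(gz)=\kappa\,n\cdot z$ with $n=g^{-1}e_1$, and $g\mapsto n$ is an open map onto $S^2$. The differential of $h\circ g$ at $z^0=(e_1+e_3)/\sqrt2$ is $\kappa$ times the orthogonal projection of $n$ to $(z^0)^\perp$. At $n=e_1$, this projection is nonzero. It is also a local diffeomorphism there, because $e_1\cdot z^0\ne0$.
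\end{proof}

\subsection{Rescaling}

Choose a Darboux chart $\varphi$ from a neighbourhood of $0\in\R^{2m}$ to $(\cO^m,\Omega_\alpha)$ with $\varphi(0)=z^0$. We use $\rD\varphi_0$ to regard elements of $T^*_{z^0}\cO^m$ as linear forms on $\R^{2m}$.

\begin{prop}\label{rescale}
    Let $\Psi$ be a finite composition of basic shears. There are a linear symplectic map $L$ and, for $\delta>0$, words $\Phi_\delta$ of cost $2\pi$ such that the maps $\psi_\delta(\zeta)=\varphi(\delta L\zeta)$ satisfy
    $$\psi_\delta^{-1}\circ\Phi_\delta\circ\psi_\delta\to\Psi\qquad\text{as }\delta\to0.$$
\end{prop}
\begin{proof}
    Write $\Psi=S[f_N,\lambda_N]\circ\dots\circ S[f_1,\lambda_1]$. By Lemmas \ref{cheap} and \ref{open}, there is a neighbourhood $\mathcal{V}$ of $\lambda_0$ in which every element has the form $\rD(\ell\circ g)_{z^0}$, where $g,g^{-1}\in H^m$ are words of cost at most $\pi/N$.

    We first move all of the $\lambda_i$ into $\mathcal{V}$ by a linear change of coordinates. Let $L_\theta$ be the symplectic map that multiplies $\xi_1$ by $\theta$, multiplies $\eta_1$ by $\theta^{-1}$, and fixes the other coordinates. Since $\lambda_i$ is positive, the number $\beta_i=\theta\lambda_i(\partial_{\xi_1})$ is positive for $\theta>0$, and
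    $$\beta_i^{-1}\lambda_i\circ L_\theta\to\xi_1\qquad\text{as }\theta\to\infty.$$
    Choose a linear symplectic map $L_*$ with $\xi_1\circ L_*=\lambda_0$, and define $L$ by $L^{-1}=L_\theta L_*$. For large $\theta$, each of the forms $\tilde\lambda_i=\beta_i^{-1}\lambda_i\circ L^{-1}$ lies in $\mathcal{V}$. The functions $\tilde f_i(s)=f_i(\beta_is)$ are again basic profiles, and
    $$L\circ\Psi\circ L^{-1}=S[\tilde f_N,\tilde\lambda_N]\circ\dots\circ S[\tilde f_1,\tilde\lambda_1].$$

    Write $\tilde\lambda_i=\rD(\ell_i)_{z^0}$, where $\ell_i=\ell\circ g_i$ and $g_i^{\pm1}$ are words of cost at most $\pi/N$. Let $\Phi_{i,\delta}$ be the time-one map, on $(\cO^m,\Omega_\alpha)$, of the Hamiltonian
    \begin{equation}\label{Hdelta}
        \delta^2\tilde f_i\left(\frac{\ell_i-\ell_i(z^0)}{\delta}\right).
    \end{equation}
    If $\tilde f_i$ is linear, then $\Phi_{i,\delta}\in g_i^{-1}C^mg_i$. If $\tilde f_i(s)=-t\sqrt{a-s}$, then \eqref{Hdelta} equals $-t\delta^{3/2}\sqrt{\delta a+\ell_i(z^0)-\ell_i}$, and so
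    $$\Phi_{i,\delta}=g_i^{-1}\circ T_{\tilde t,\tilde a}\circ g_i,\qquad\tilde t=t\delta^{3/2}/\sqrt2,\qquad\tilde a=\delta a+\ell_i(z^0).$$
    In either case, $\Phi_{i,\delta}$ is a word of cost at most $2\pi/N$. Therefore $\Phi_\delta=\Phi_{N,\delta}\circ\dots\circ\Phi_{1,\delta}$ is a word of cost at most $2\pi$. By Lemma \ref{cheap}(i), it is also a word of cost exactly $2\pi$.

    The chart $\varphi_\delta(\zeta)=\varphi(\delta\zeta)$ pulls $\Omega_\alpha$ back to $\delta^2$ times the standard form. In this chart, the flow of \eqref{Hdelta} is thus generated, with respect to the standard form, by
    $$\zeta\mapsto\tilde f_i\left(\frac{\ell_i(\varphi(\delta\zeta))-\ell_i(z^0)}{\delta}\right).$$
    As $\delta\to0$, these functions converge to $\tilde f_i\circ\tilde\lambda_i$, with all derivatives, on compact subsets of its domain. Hence $\varphi_\delta^{-1}\circ\Phi_{i,\delta}\circ\varphi_\delta\to S[\tilde f_i,\tilde\lambda_i]$. Composing these limits gives $\varphi_\delta^{-1}\circ\Phi_\delta\circ\varphi_\delta\to L\circ\Psi\circ L^{-1}$. Since $\psi_\delta=\varphi_\delta\circ L$, the result follows.
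\end{proof}

We can now assemble the three approximations.

\begin{proof}[Proof of Theorem \ref{main}]
    Choose a bounded open ball $U'$ containing $K\cup F(K)$. After decreasing $\e$, we may assume that $U'$ contains the closed $\e$-neighbourhood of $F(K)$.

    By Proposition \ref{attainable}, there is a composition $\Psi$ of basic shears, defined near $K$, with $\|\Psi-F\|_{C^k(K)}<\e/3$. By Proposition \ref{rescale}, we can fix $\delta>0$ so small that $\psi=\psi_\delta$ is defined on the closure of $U'$ and
    $$\|\psi^{-1}\circ\Phi_\delta\circ\psi-\Psi\|_{C^k(K)}<\e/3.$$
    The word $\Phi_\delta$ has cost $2\pi$. By Proposition \ref{realise}, there are frequencies, an admissible $\rho_0$ and an energy $E$ such that $\ell<w(0)$ on $\psi(U')$ and the return map $\Pi$ satisfies
    $$\|\psi^{-1}\circ\Pi\circ\psi-\psi^{-1}\circ\Phi_\delta\circ\psi\|_{C^k(K)}<\e/3.$$
    The first of these conditions says that $\psi(U')\subseteq\Sigma$. The map $\psi^{-1}\circ\Pi\circ\psi$ is symplectic, because $\Pi$ preserves $\Omega_\alpha$ and $\psi^*\Omega_\alpha$ is a constant multiple of the standard form. This proves (ii), and (i) holds for the corresponding manifold $\cN$ by Proposition \ref{invariant}.
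\end{proof}

\section{Hyperbolic sets}\label{hypsection}

Theorem \ref{main} concerns symplectic maps, but it also captures the hyperbolic part of arbitrary smooth dynamics. We use two standard facts. First, a compact invariant set of a diffeomorphism is hyperbolic if and only if the push-forward operator on continuous vector fields along that set has no spectrum on the unit circle \cite{Mather}. Second, if $\Lambda$ is a hyperbolic set of $F$, then any map that is sufficiently $C^1$-close to $F$ on a neighbourhood of $\Lambda$ has a nearby compact invariant set on which it is topologically conjugate to $F|_\Lambda$ \cite[Theorem 18.2.1]{KH}.

\begin{lem}\label{lift}
    Let $\Lambda$ be a hyperbolic set of a smooth diffeomorphism $f$ of a closed manifold $N$. For some $m$, there is a symplectic diffeomorphism $F$ of $\R^{2m}$ with a hyperbolic set on which it is conjugate to $f|_\Lambda$.
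\end{lem}
\begin{proof}
    Embed $N$ in $\R^n$, and let $\pi$ be the nearest-point projection onto $N$ from a tubular neighbourhood. Choose smooth maps $f_\pm:\R^n\to\R^n$ that agree with $f^{\pm1}\circ\pi$ near $N$. For $\delta\in\R$, define $f_\delta(x,y)=(\bar x,\bar y)$ on $\R^n\times\R^n$ by
    $$\bar x=f_+(x)+\delta y,\qquad\bar y=x-f_-(\bar x).$$
    When $\delta\ne0$, we can solve these equations smoothly for $x$ and then for $y$, so $f_\delta$ is a diffeomorphism of $\R^{2n}$. For every $\delta$, it preserves $N\times\{0\}$ and acts on it by $f$.

    The derivative of $f_\delta$ induces a map on the quotient bundle $T\R^{2n}|_{N\times\{0\}}/TN$, whose fibres consist of pairs $(X^\perp,Y)$ with $X^\perp$ normal to $N$ and $Y\in\R^n$. When $\delta=0$, this map is $(X^\perp,Y)\mapsto(0,X^\perp)$, and its square vanishes. For small $\delta\ne0$, its square is therefore a uniform contraction. The push-forward operator along $\Lambda\times\{0\}$ is block triangular. Its block on $TN$ has no spectrum on the unit circle, and its quotient block has spectral radius less than one. Hence $\Lambda\times\{0\}$ is a hyperbolic set of $f_\delta$.

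    Let $F$ be the cotangent lift of $f_\delta$ to $T^*\R^{2n}=\R^{4n}$. It is a symplectic diffeomorphism that preserves the zero section. Along the zero section, its derivative is $\rD f_\delta\oplus(\rD f_\delta)^{-T}$, so the copy of $\Lambda$ in the zero section is hyperbolic for $F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hyperbolic}]
    Apply Theorem \ref{main} with $k=1$ to each of the following countably many choices: $m\ge1$; a composition of maps \eqref{henon} with rational coefficients; a closed ball $K$ of integer radius centred at the origin; and $\e=1/n$ with $n\ge1$. Let $\mathcal{L}_1,\mathcal{L}_2,\dots$ be the resulting compact energy levels.

    If $u(t)$ solves \eqref{Euler} and $\delta>0$, then $\delta u(\delta t)$ also solves \eqref{Euler}, with a rescaled pressure. So each set $\delta\mathcal{L}_i$ is invariant and carries the same dynamics as $\mathcal{L}_i$, at a different speed. Choose $\delta_i>0$ so small that the sets $\delta_i\mathcal{L}_i$ lie in the given neighbourhood of zero and converge to zero in the smooth topology. Then
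    $$\mathcal{K}=\{0\}\cup\bigcup_i\delta_i\mathcal{L}_i$$
    is compact and invariant.

    Given $f$ and $\Lambda$, let $F$ be as in Lemma \ref{lift}, and let $K$ be a ball of integer radius whose interior contains the corresponding hyperbolic set. By Theorem \ref{turaev}, some of the maps $\psi^{-1}\circ\Pi\circ\psi$ in our countable list are arbitrarily close to $F$ in $C^1(K)$. By the persistence of hyperbolic sets, one of the return maps $\Pi$ has a compact invariant set $\Lambda'\subset\Sigma$ on which it is conjugate to $f|_\Lambda$. The Euler flow on the union of the orbits through $\Lambda'$ is the suspension of $\Pi|_{\Lambda'}$ whose roof function is the return time. Multiplying this union by the appropriate $\delta_i$ gives the required subset of $\mathcal{K}$.
\end{proof}

\end{document}
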